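# Almost sure diffusivity of linear systems and directed polymers in the whole regular growth phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nagahata and Yoshida proved a central limit theorem for the particle density of a class of linear systems on $\mathbb Z^d$. Their theorem holds in probability, for bounded finite-range updates, when the normalized total mass is bounded in $L^2$. We prove that it holds almost surely whenever the normalized mass has a positive limit. Apart from coalescing random walks, for which the statement is false, the only assumption is that the mean update kernel has finite mass and finite second moment. We also obtain an almost sure invariance principle and convergence of moments. The same proof gives the almost sure invariance principle for lattice directed polymers in the entire weak disorder phase, including the critical point.

## 1. Introduction

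### 1.1 The model

We write $|\cdot|$ for the $\ell^1$ norm. Let $K=(K_x)_{x\in\mathbb Z^d}$ be a nonnegative random vector such that, for some $p\ge2$,
$$\sum_x(1+|x|^p)\,\mathbb E K_x<\infty. \tag{1.1}$$
The process $\eta_t$ starts from a deterministic $\eta_0\ge0$ with $0<|\eta_0|<\infty$. Each site $z$ is updated at rate one, using a fresh copy of $K$:
$$\eta_z\mapsto K_0\eta_z,\qquad \eta_x\mapsto\eta_x+K_{x-z}\eta_z\quad(x\ne z).$$
The *dual process* uses the update $\eta_z\mapsto\sum_yK_y\eta_{z+y}$ instead. Examples include the binary contact path process and the potlatch and smoothing processes. Section 2 gives a construction that also covers unbounded and infinite-range $K$.

Put
$$\bar\eta_t=e^{-(\mathbb E|K|-1)t}\eta_t,\qquad W_t=|\bar\eta_t|,\qquad \rho_t=\bar\eta_t/W_t,\qquad R_t=\sum_x\rho_{t,x}^2,$$
with $\rho_t=0$ when $W_t=0$. The nonnegative martingale $W_t$ has a limit $W_\infty$. *Regular growth* means $\mathbb P(W_\infty>0)>0$.

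Let $m=\sum_x x\,\mathbb EK_x$, and let $\nu$ be the centered Gaussian law with covariance $\sum_x x_ix_j\mathbb EK_x$. The central limit theorem in question is
$$\lim_{t\to\infty}\sum_x f\Big(\frac{x-mt}{\sqrt t}\Big)\bar\eta_{t,x}=W_\infty\int f\,d\nu. \tag{1.2}$$

### 1.2 Previous results

Nagahata and Yoshida [12, Theorem 1.2.1] consider bounded, finite-range, genuinely $d$-dimensional $K$ satisfying an orthogonality condition. They prove (1.2) in $L^2$, for $f\in C_b(\mathbb R^d)$, when $\sup_t\mathbb EW_t^2<\infty$. This gives convergence of the density in probability. In [13] they removed the orthogonality condition, still within the $L^2$ regime.

More is known for directed polymers, the discrete-time analogue, where regular growth is called weak disorder.

* **Almost sure convergence in the $L^2$ regime** goes back to Imbrie–Spencer [7], Bolthausen [2] and Albeverio–Zhou [1].
* **Convergence in probability throughout weak disorder** is due to Comets and Yoshida [5]. Nakashima [15] extended the polymer results to discrete-time linear stochastic evolutions. Lacoin [11] treated polymer weights having only a first moment.
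* **A local limit theorem in $L^p$** throughout weak disorder was recently proved by Junk and Lacoin [10].
* For the **Brownian polymer** in a Poisson environment, Junk [9] proved an almost sure central limit theorem throughout weak disorder. That model has a shear invariance which lattice models lack.

For lattice polymers, almost sure convergence throughout weak disorder is described as expected in the introduction of [8], and [11] obtains it along a subsequence. To my knowledge it has remained open, both for these polymers and for linear systems.

### 1.3 New results

Call $K$ *coalescing* if $K=\delta_Y$ almost surely for a random site $Y$ with $\mathbb P(Y\neq0)>0$.

**Theorem 1.** *Let $d\ge1$, assume (1.1), and suppose that $K$ is not coalescing.*

1. *Almost surely, (1.2) holds for every $f\in C_b(\mathbb R^d)$. Thus the rescaled density converges weakly to $\nu$ almost surely on $\{W_\infty>0\}$. Under regular growth, (1.2) also holds in $L^1$. It holds in $L^\alpha$, $\alpha>1$, whenever $\sup_t\mathbb EW_t^\alpha<\infty$.*
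2. *Let $\eta_0=\delta_0$. Almost surely on $\{W_\infty>0\}$, the law of the rescaled ancestral path of a uniformly sampled unit of mass converges to that of Brownian motion. The path law is $\mu_t/W_t$, defined in Section 2.*
3. *Let $\eta_0=\delta_0$, and assume regular growth and $\mathbb P(|K|\ne1)>0$. Then almost surely (1.2) holds for every continuous $f$ with $f(x)=O(|x|^q)$ at infinity for some $q<p/2$. Moreover, $\mathbb E[W_tR_t]=o(1/t)$.*

*The same statements hold for the dual process, with $-m$ in place of $m$, if $\mathbb E|K|^2<\infty$ and $\mathbb P(|K|\ne1)>0$.*

The exception is necessary. If $K$ is coalescing and $\eta_0=\delta_0$, then $\eta_t$ is always a unit point mass, so it cannot converge to $\nu$ after rescaling. Part 1 therefore determines exactly which $K$ satisfying (1.1) obey (1.2).

The hypotheses of [12] imply $\mathbb P(|K|\neq1)>0$, and they imply (1.1) for every $p$. In that setting, regular growth alone gives almost sure convergence of all moments on $\{W_\infty>0\}$. Section 7 shows that, within that setting and in every $d\ge3$, regular growth is strictly weaker than the $L^2$ condition. The overlap bound in part 3 is weaker than the $t^{-d/2}$ bound of [12], but it needs no $L^2$ condition.

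**Theorem 2.** *Let $(\zeta_{n,x})$ be i.i.d., nonnegative and of mean one. Let $\mathbf P$ be the law of a random walk $X$ on $\mathbb Z^d$ whose steps have mean $m$ and finite variance. Put*
$$Z_n=\mathbf E\prod_{i=1}^n\zeta_{i,X_i},\qquad d\mathbf P_n^\zeta=Z_n^{-1}\prod_{i=1}^n\zeta_{i,X_i}\,d\mathbf P .$$
*Almost surely on $\{\lim_n Z_n>0\}$, the law of $\big(n^{-1/2}(X_{\lfloor ns\rfloor}-m\lfloor ns\rfloor)\big)_{s\le1}$ under $\mathbf P^\zeta_n$ converges weakly to that of Brownian motion with the covariance of one step. If the steps have moments of all orders, all moments of the rescaled endpoint converge as well.*

For the standard polymer in $d\geq 3$, weak disorder holds for all $\beta\le\beta_c$, and $\beta_c$ is strictly larger than the $L^2$ threshold; see [10] and the references there. Theorem 2 covers this whole range.

### 1.4 Method

We use three existing ideas.

* Convergence of $W_t$ to a positive limit controls the overlap [3, 4, 14].
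* The fluctuations of restricted masses are controlled by those of the total mass [5, 11].
* One can restart the process at a stopping time and apply Jensen's inequality [8].

There are two new steps. The first is a square-function estimate (Proposition 8), which treats all time scales $4^k$ at once and so requires no rate of convergence for $W_t$. It needs an overlap bound with an unbounded weight outside the diffusive window. The second new step (Proposition 7) derives this weighted bound from the unweighted one, by restarting paths when they leave dyadic balls.

## 2. A common setting

Let $D=(D_{u,v})_{u,v\in\mathbb Z^d}$ be a random real matrix. Set
$$\Lambda=\sum_{u,v}|D_{u,v}|,\qquad a_y=\sum_u\mathbb ED_{u,u+y},\qquad b_y=\sum_u\mathbb E|D_{u,u+y}|.$$
We assume $\sum_y(1+|y|^p)b_y<\infty$ for some $p\ge2$. Paths in $\mathbb Z^d$ start at $0$, are right-continuous, and have finitely many jumps in bounded intervals.

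**Continuous time.** Assume that $I+D$ has nonnegative entries. Let $N$ be a Poisson process of triples $(s,z,D)$ with intensity
$$N^c=ds\otimes\text{counting measure}\otimes\text{law}(D).$$
Put $\kappa=\sum_ya_y$. A path $\gamma$ that jumps only at times of $N$ receives the weight
$$w_t(\gamma)=e^{-\kappa t}\prod_{(s,z,D)\in N,\ s\le t}(I+D)_{\gamma_{s-}-z,\,\gamma_s-z}.$$
The product converges absolutely because $b_0<\infty$. Let $\mathbf P$ be the law of the walk $X$ that jumps by $y\ne0$ at rate $a_y$.

**Discrete time.** Let $\mathbf P$ be the law of a walk with step distribution $\pi$, where $\sum_y|y|^p\pi(y)<\infty$. Assume $\mathbb ED=0$. Let $N$ consist of the triples $(n,z,D^{n,z})$, $n\ge1$, $z\in\mathbb Z^d$, where the $D^{n,z}$ are independent copies of $D$. Let $N^c$ be its mean measure. Assume that
$$A_n(x,y)=\pi(y-x)+\sum_zD^{n,z}_{x-z,y-z}\ge0,$$
and put $w_t(\gamma)=\prod_{n\le t}A_n(\gamma_{n-1},\gamma_n)$. Paths are constant on each interval $[n,n+1)$.

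**Path measures.** In both cases let $\mu_t=\sum_\gamma w_t(\gamma)\delta_\gamma$, a measure on paths over $[0,t]$. Put $\bar\eta_{t,x}=\mu_t(X_t=x)$, and define $W_t,\rho_t,R_t$ as before. Let $\mathcal F_t$ be the filtration of $N$, and let $(\theta_sX)_u=X_{s+u}-X_s$.

For nonnegative functions $g$ of the path on $[0,t]$,
$$\mathbb E\mu_t(g)=\mathbf Eg. \tag{2.1}$$
In discrete time this follows from independence. In continuous time it follows from the Mecke formula: a jump of size $y$ contributes $a_y\,ds$, and the remaining factors of the product have mean $e^{a_0t}$.

The weights are multiplicative. Let $g,g'\ge0$ depend on the path on $[0,s]$ and $[0,t-s]$ respectively, with $s$ an integer in discrete time. Then
$$\mu_t(g\cdot g'\circ\theta_s;\,X_s=y)=\mu_s(g;\,X_s=y)\,\mu^{s,y}_{t-s}(g'), \tag{2.2}$$
where $\mu^{s,y}$ is built from the shifted environment. It is a copy of $\mu$ independent of $\mathcal F_s$. In particular $W_t$ is a mean-one martingale.

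Our nondegeneracy assumption is the following.

**(N)** $\mathbb P(\sum_{u,v}D_{u,v}\ne0)>0$, and at least one of the following holds:

* (i) $D_{u,v}=0$ for $u\ne0$, and $\sum_v\max(-D_{0,v},0)\le1$;
* (ii) $\mathbb E\Lambda^2<\infty$.

Put
$$\hat X_t=X_t-\mathbf EX_t,\qquad X_t^*=\sup_{s\le t}|\hat X_s|,\qquad X^{(t)}=(t^{-1/2}\hat X_{st})_{s\in[0,1]}.$$
We use the same notation for a deterministic path $\gamma$. The Doob and Marcinkiewicz–Zygmund inequalities give
$$\mathbf E(X_T^*)^p\le CT^{p/2},\qquad T=1,2,\dots \tag{2.3}$$
Let $\mathbb D$ be the Skorokhod space of $\mathbb R^d$-valued paths on $[0,1]$, and let $\|\cdot\|$ be the supremum norm. By Donsker's theorem, $X^{(t)}$ converges in law under $\mathbf P$ to a Brownian motion $B$ with the covariance of $X_1$.

**Theorem 3.** *Assume (N) and $\mathbb P(W_\infty>0)>0$. Almost surely,*
$$\mu_t\big(f(X^{(t)})\big)\longrightarrow W_\infty\,\mathbf Ef(B)$$
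*for every continuous $f:\mathbb D\to\mathbb R$ such that $|f(\omega)|\le C(1+\|\omega\|)^q$ for some $C$ and some $q<p/2$. Moreover, $t\mapsto\mathbb E[W_tR_t]$ is nonincreasing and integrable, hence $o(1/t)$.*

Sections 3–5 prove Theorem 3. Constants $C$ may change from line to line.

## 3. A martingale representation

Let $F$ be a measurable function of the path on $[0,T]$. For $s\le T$, let $F_s(\gamma)$ be the mean of $F$ when the path follows $\gamma$ on $[0,s]$ and then continues with independent increments of the reference walk.

For a path $\gamma$ on $[0,s)$, let $\gamma\oplus y$ be its extension with value $\gamma_{s-}+y$ at time $s$. Let $\mu_{s-}$ be the path measure built from the environment strictly before time $s$. Define the predictable function
$$J^F(s,z,D)=\sum_{u,v}D_{u,v}\;\mu_{s-}\big(F_s(X\oplus(v-u));\,X_{s-}=z+u\big).$$

**Lemma 4.** *If $|F|\le C(1+X_T^*)^p$, then $\mathbb E\int_{(0,T]}|J^F|\,dN^c<\infty$, and almost surely*
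$$\mu_t(F_t)=\mathbf EF+\int_{(0,t]}J^F\,d(N-N^c)\qquad\text{for all }t\le T. \tag{3.1}$$

*Proof.* We have $|F_s(\gamma\oplus y)|\le C(1+\gamma^*_{s-})^p(1+|y|)^p$. By (2.1), (2.3) and the assumption on $b$, the integrability claim holds even with $|D_{u,v}|$ and $|F|$ in the definition of $J^F$. By truncation, it is therefore enough to prove (3.1) for bounded $F$.

In discrete time, the definition of $A_n$ gives
$$\mu_n(F_n)=\mu_{n-1}(F_{n-1})+\sum_zJ^F(n,z,D^{n,z}).$$
The $N^c$ integral vanishes because $\mathbb ED=0$.

In continuous time, take a path $\gamma$ with finitely many jumps, all at times of $N$. Let $s_0$ be its last jump time, with $s_0=0$ for the constant path. Put $M_t(\gamma)=\mathbf 1_{\{t\ge s_0\}}w_t(\gamma)F_t(\gamma)$, so that $\mu_t(F_t)=\sum_\gamma M_t(\gamma)$.

Conditioning on the first jump of the continuation shows that $F_t(\gamma)$ is Lipschitz in $t\ge s_0$. Its derivative is almost everywhere
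$$-\sum_{y\ne0}a_y\big(F_t(\gamma\oplus y)-F_t(\gamma)\big).$$
Thus $M(\gamma)$ changes in only two ways:

* for $t>s_0$ it has drift $-w_t(\gamma)\sum_ya_yF_t(\gamma\oplus y)$;
* at a point $(s,z,D)$ of $N$ with $s\ge s_0$, it jumps by $w_{s-}(\gamma)D_{\gamma_{s-}-z,\gamma_s-z}F_s(\gamma)$.

Summing over $\gamma$, the drifts give $-\int J^FdN^c$ and the jumps give $\int J^FdN$. The rearrangement is legitimate because the total variations on $[0,T]$ have expected sum at most $2T\,\mathbb E\Lambda\,\sup|F|$. ∎

## 4. Overlap estimates

Throughout Sections 4 and 5 we assume the hypotheses of Theorem 3. Define
$$\varphi(u)=\frac{u^2}{1+u},\qquad\Phi(u)=\mathbb E\varphi(\Lambda u),\qquad u\ge0.$$
If $\mathbb E\Lambda^2<\infty$, then $\Phi(u)$ is comparable to $u^2$ on $[0,1]$. Using $\Phi$ lets us treat heavy tails at the same time.

Both functions are increasing and convex, and vanish at $0$. Also
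$$\Phi(u)\le u\,\mathbb E\Lambda,\qquad \min(\lambda,\lambda^2)\Phi(u)\le\Phi(\lambda u)\le\max(\lambda,\lambda^2)\Phi(u), \tag{4.1}$$
and the scaling bounds hold for $\varphi$ as well.

Suppose that $\alpha_i,w_i\ge0$, that $\sum_i w_i\le w$, and that $\alpha_i=0$ whenever $w_i=0$. With the convention $0\,\Phi(0/0)=0$, Jensen's inequality gives
$$w\,\Phi\Big(\frac{\sum_i\alpha_i}{w}\Big)\le\sum_iw_i\,\Phi\Big(\frac{\alpha_i}{w_i}\Big). \tag{4.2}$$

### 4.1 The unweighted estimate

Put $S_t=\sum_x\Phi(\rho_{t,x})$, so that $S_t\le\mathbb E\Lambda$.

**Lemma 5.** $\displaystyle\mathbb E\int_0^\infty W_tS_t\,dt<\infty$.

*Proof.* **Step 1: the jumps of $W$.** Let $c_u=\sum_vD_{u,v}$. Lemma 4 with $F=1$ gives $W_t=1+\int_{(0,t]} J\,d(N-N^c)$, where
$$J(s,z,D)=\sum_uc_u\bar\eta_{s-,z+u}.$$
Let $\psi(x)=e^{-x}-1+x$, and note that $\psi(x)\ge\varphi(|x|)/2$ for all real $x$. We claim that
$$\mathbb E\int e^{-W_{s-}}\psi(J)\,dN^c\le1. \tag{4.3}$$

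In continuous time, the change-of-variables formula shows that the expected integral over $(0,t]$ equals $\mathbb Ee^{-W_t}-e^{-1}$.

In discrete time, let $e_z$ be the average of $\psi(J(n,z,D))$ over $D$. For a finite set $V$, Jensen's inequality and independence give
$$\mathbb E[e^{-W_n}\mid\mathcal F_{n-1}]\ge e^{-W_{n-1}}\prod_{z\in V}(1+e_z)\ge e^{-W_{n-1}}\Big(1+\sum_{z\in V}e_z\Big).$$
Let $V\uparrow\mathbb Z^d$, take expectations, and sum over $n$. This proves (4.3).

**Step 2: these jumps control $S$.** We show that there is $\delta_1>0$ such that every probability vector $\rho$ satisfies
$$\sum_z\mathbb E\,\varphi\Big(\Big|\sum_uc_u\rho_{z+u}\Big|\Big)\ge\delta_1\sum_x\Phi(\rho_x). \tag{4.4}$$

In case (i) of (N), only $c_0$ can be nonzero, and $\Lambda\le|c_0|+2$. Convexity and scaling give
$$\varphi(\Lambda u)\le2\varphi(|c_0|u)+8\varphi(u),\qquad \mathbb E\varphi(|c_0|u)\ge\mathbb E[1\wedge c_0^2]\,\varphi(u).$$
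These two bounds imply (4.4).

In case (ii), fix $D$ with $c:=\sum_uc_u\ne0$, and write $(Q\rho)_z=\sum_uc_u\rho_{z+u}$. Put $k_\varepsilon(x)=e^{-\varepsilon|x|}$ and $g=\rho*k_\varepsilon$. Since $|g(z+u)-g(z)|\le(e^{\varepsilon|u|}-1)g(z)$,
$$\|Qg-cg\|_2\le\sum_u|c_u|\min(2,e^{\varepsilon|u|}-1)\,\|g\|_2.$$
Let $\varepsilon=\varepsilon(D)$ be the largest element of $\{1,\frac12,\frac13,\dots\}$ for which the last sum is at most $|c|/2$. Young's inequality and $g\ge\rho$ give
$$\|k_\varepsilon\|_1\|Q\rho\|_2\ge\|Qg\|_2\ge\tfrac12|c|\,\|\rho\|_2.$$
Also $\sum_z\varphi(|(Q\rho)_z|)\ge\|Q\rho\|_2^2/(1+\Lambda)$. Average over $D$ and use $\Phi(u)\le u^2\mathbb E\Lambda^2$ to obtain (4.4).

By (4.3), (4.4) and scaling, $\int_0^\infty e^{-W_t}(1\wedge W_t^2)S_t\,dt<\infty$ almost surely. Consequently $I_t:=\int_0^tS_s\,ds$ has a finite limit almost surely on $\{W_\infty>0\}$.

**Step 3: integrability.** This is an argument of Khas'minskii type. For integers $i\le s$, (2.2) and (4.2) give
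$$W_sS_s\le\sum_y\bar\eta_{i,y}W^{i,y}_{s-i}S^{i,y}_{s-i},\qquad\text{hence}\qquad \mathbb E[W_sS_s\mid\mathcal F_i]\le W_i\,\mathbb E[W_{s-i}S_{s-i}]. \tag{4.5}$$
Choose $L$ such that $\delta:=\mathbb E[W_\infty;I_\infty<L]>0$. Let $\tau$ be the first integer $i$ with $I_i\ge L$. For an integer $T$, put $G_T=\mathbb E\int_0^TW_sS_s\,ds$, which is at most $T\,\mathbb E\Lambda$.

By the martingale property, the contribution to $G_T$ from times before $\tau$ is
$$\mathbb E[W_TI_{T\wedge\tau}]\le L+\mathbb E\Lambda.$$
By (4.5), the remaining contribution is at most
$$G_T\,\mathbb E[W_\tau;\tau\le T]=G_T\big(1-\mathbb E[W_T;\tau>T]\big)\le(1-\delta)G_T.$$
Here we used $W_T\ge\mathbb E[W_\infty\mid\mathcal F_T]$. Hence $G_T\le(L+\mathbb E\Lambda)/\delta$ for all $T$. ∎

### 4.2 The weighted estimate

A *weight* is a jointly measurable family $h=(h_t)_{t\ge0}$ of nonnegative functions, with $h_t$ depending on the path on $[0,t]$. Define
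$$\mathcal E(h)=\mathbb E\int_0^\infty W_t\sum_x\Phi\Big(\frac{\mu_t(h_t;X_t=x)}{W_t}\Big)dt.$$
Lemma 5 says that $\mathcal E(1)<\infty$.

**Lemma 6.** *The functional $\mathcal E$ is monotone and has the following properties.*

* *(a) $\mathcal E(\lambda h)\le\lambda^2\mathcal E(h)$ for $\lambda\ge1$. If $\lambda_j\ge0$ and $\sum\lambda_j\le1$, then $\mathcal E(\sum\lambda_jh^j)\le\sum\lambda_j\mathcal E(h^j)$.*
* *(b) $\sum_j\mathcal E(h^j)\le\mathcal E(\sum_jh^j)$, with equality if the $h^j$ are supported on disjoint time intervals.*
* *(c) $\mathcal E(h)\le\mathbb E\Lambda\int_0^\infty\mathbf Eh_t\,dt$.*
* *(d) Let $\sigma$ be a stopping time of $X$ with values in $\{0,1,\dots,\infty\}$, let $g$ be a weight, and put $h_t=\mathbf 1_{\{\sigma\le t\}}\,g_{t-\sigma}\circ\theta_\sigma$. Then $\mathcal E(h)\le\mathbf P(\sigma<\infty)\,\mathcal E(g)$.*

*Proof.* Monotonicity and (a)–(c) follow from the monotonicity, convexity and superadditivity of $\Phi$, together with (4.1) and (2.1).

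For (d), put $\alpha_{i,y}=\mu_i(\sigma=i,X_i=y)$. By (2.2),
$$\mu_t(h_t;X_t=x)=\sum_{i\le t}\sum_y\alpha_{i,y}\,\mu^{i,y}_{t-i}(g_{t-i};X_{t-i}=x-y),\qquad W_t\ge\sum_{i\le t}\sum_y\alpha_{i,y}W^{i,y}_{t-i}.$$
Apply (4.2), sum over $x$, and integrate over $t$. Since $\alpha_{i,y}$ is independent of $\mu^{i,y}$, we get
$$\mathcal E(h)\le\sum_{i,y}\mathbb E\alpha_{i,y}\;\mathcal E(g)=\mathbf P(\sigma<\infty)\,\mathcal E(g).\qquad∎$$

Let $\ell(t)=\min\{2^k:k\ge0,\ 4^k\ge t\}$. This is a left-continuous dyadic version of $1\vee\sqrt t$.

**Proposition 7.** *Let $0<q<p/2$ and $H_t=(1+X_t^*/\ell(t))^q$. Then $\mathcal E(H)<\infty$.*

*Proof.* For $r>0$ put $g^r_t=\mathbf 1\{r/2\le X_t^*<4r\}$. We first show that, for integers $T\ge1$,
$$\mathcal E\big(\mathbf 1\{t\le T,\ r\le X_t^*<2r\}\big)\le C\,\frac{T^{p/2}}{r^p}\,\mathcal E(g^r)+C\,T\,\mathbf P(X_1^*>r/4). \tag{4.6}$$

Define two stopping times, with $\min\emptyset=\infty$:
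$$\sigma=\min\{i\in\{1,\dots,T\}:X_i^*\ge r/4\},\qquad \sigma'=\min\{i\in\{1,\dots,T\}:X_1^*\circ\theta_{i-1}>r/4\}.$$
We use the fact that $|X_t^*-X^*_{t-i}\circ\theta_i|\le X_i^*$ for integers $i\le t$.

Suppose that $t\le T$ and $r\le X_t^*<2r$. Suppose also that $\sigma'>t$ and $X^*_{t-\lfloor t\rfloor}\circ\theta_{\lfloor t\rfloor}\le r/4$. Then $X^*_{\lfloor t\rfloor}\ge3r/4$, so $\sigma\le t$. Moreover $X^*_\sigma\le X^*_{\sigma-1}+r/4<r/2$. It follows that $X^*_{t-\sigma}\circ\theta_\sigma\in[r/2,4r)$.

The indicator in (4.6) is therefore at most
$$\mathbf 1_{\{\sigma\le t\}}\,g^r_{t-\sigma}\circ\theta_\sigma+\mathbf 1_{\{\sigma'\le t\}}+\mathbf 1\{t\le T,\ X^*_{t-\lfloor t\rfloor}\circ\theta_{\lfloor t\rfloor}>r/4\}.$$
By Lemma 6(d) for the first two weights and Lemma 6(c) for the third, their $\mathcal E$-values are at most
$$\mathbf P(X_T^*\ge r/4)\,\mathcal E(g^r),\qquad T\,\mathbf P(X_1^*>r/4)\,\mathcal E(1),\qquad T\,\mathbf P(X_1^*>r/4)\,\mathbb E\Lambda.$$
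Now (2.3), Lemma 5 and Lemma 6(a) give (4.6).

For $j\ge0$ put $h_t^j=\mathbf 1\{2^j\le X_t^*/\ell(t)<2^{j+1}\}$. Split time according to the value $\ell(t)=2^k$, and apply (4.6) with $T=4^k$ and $r=2^{j+k}$. This gives
$$\mathcal E(h^j)\le C2^{-pj}\sum_{k\ge0}\mathcal E\big(g^{2^{j+k}}\big)+C\sum_{k\ge0}4^k\,\mathbf P(X_1^*>2^{j+k-2}).$$

The key point is that $\sum_kg^{2^{j+k}}\le3$. By Lemma 6(a),(b), the first sum is thus at most $9\,\mathcal E(1)$. With $Y=2^{2-j}X_1^*$, the second sum is at most
$$\tfrac43\mathbf E[Y^2;Y>1]\le\tfrac43\mathbf EY^p\le C2^{-pj}.$$
Hence $\mathcal E(h^j)\le C2^{-pj}$.

Finally, $H\le C(1+\sum_j2^{qj}h^j)$. Choose $0<\varepsilon<p-2q$, and let $(\lambda_j)$ be the probability vector proportional to $2^{-\varepsilon j}$. By Lemma 6(a),
$$\mathcal E\Big(\sum_j2^{qj}h^j\Big)\le\sum_j\lambda_j^{-1}2^{2qj}\mathcal E(h^j)\le C\sum_j2^{(\varepsilon+2q-p)j}<\infty.\qquad∎$$

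## 5. The square function and the proof of Theorem 3

Fix $q\in[\frac12,\frac p2)$. Consider measurable $f:\mathbb D\to\mathbb R$ satisfying
$$|f(\omega)-f(\omega')|\le C\|\omega-\omega'\|^{1/2}(1+\|\omega\|+\|\omega'\|)^{q-1/2}. \tag{5.1}$$
Bounded Lipschitz functions satisfy (5.1), and so does $(1+\|\omega\|)^q$. Put
$$F^k=f(X^{(4^k)})-\mathbf Ef(X^{(4^k)}).$$

**Proposition 8.** *Almost surely,*
$$\sum_{k\ge0}\ \sup_{t\le4^k}|\mu_t(F^k_t)|^2<\infty.$$

*Proof.* **Step 1: dependence on the past.** We claim that
$$|F^k_s(\gamma)|\le C\,\big(\ell(s)2^{-k}\big)^{1/2}H_s(\gamma),\qquad s\le4^k. \tag{5.2}$$
Let $X$ have law $\mathbf P$. Let $X'$ follow $\gamma$ up to time $s$ and then use the increments of $X$. Write $\omega,\omega'$ for their rescalings at time $4^k$, and put $Y=(\gamma_s^*+X_s^*)/\ell(s)$. Then
$$\|\omega-\omega'\|\le\ell(s)2^{-k}Y\le Y.$$
By (5.1),
$$|f(\omega)-f(\omega')|\le C(\ell(s)2^{-k})^{1/2}(1+Y+2\|\omega\|)^q.$$
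Taking expectations and using (2.3) proves (5.2).

**Step 2: summing over scales.** Put $J_k=J^{F^k}\mathbf 1_{\{s\le4^k\}}$ and $\Gamma=(\sum_kJ_k^2)^{1/2}$. We show that
$$\int\varphi(\Gamma)\,dN^c<\infty\quad\text{almost surely.} \tag{5.3}$$

We have $\sum_{k:4^k\ge s}\ell(s)2^{-k}=2$. We also have
$$H_s(\gamma\oplus y)\le CH_{s-}(\gamma)+C\chi_s(y),\qquad \chi_s(y):=(|y|/\ell(s))^q\,\mathbf 1_{\{|y|>\ell(s)\}}.$$
Put $U_{s,x}=\mu_{s-}(H_{s-};X_{s-}=x)$. By (5.2) and Minkowski's inequality, $\Gamma\le C(\Gamma_1+\Gamma_2)$, where
$$\Gamma_1=\sum_{u,v}|D_{u,v}|\,U_{s,z+u},\qquad \Gamma_2=\sum_{u,v}|D_{u,v}|\,\chi_s(v-u)\,\bar\eta_{s-,z+u}.$$

For $\Gamma_2$, a first-moment bound suffices:
$$\mathbb E\int\Gamma_2\,dN^c\le\sum_yb_y\sum_{k\ge0:\,2^k<|y|}4^k(|y|2^{-k})^q\le C\sum_yb_y|y|^p<\infty.$$

For $\Gamma_1$, Jensen's inequality with weights $|D_{u,v}|/\Lambda$ gives $\sum_z\varphi(\Gamma_1)\le\sum_x\varphi(\Lambda U_{s,x})$. Using (4.1), we get
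$$\begin{aligned}\int\varphi(\Gamma_1)\,dN^c&\le\int_0^\infty\sum_x\Phi\big(\mu_t(H_t;X_t=x)\big)\,dt\\&\le\Big(1\vee\sup_tW_t\Big)\int_0^\infty W_t\sum_x\Phi\Big(\frac{\mu_t(H_t;X_t=x)}{W_t}\Big)dt.\end{aligned}$$
In discrete time, the term at time $n$ corresponds to the integral over $(n-1,n)$, where the integrand is constant. The right side is finite almost surely by Proposition 7. Since $\varphi(\Gamma)\le C(\varphi(\Gamma_1)+\Gamma_2)$, this proves (5.3).

**Step 3: the martingale estimate.** Since $\mathbf EF^k=0$, Lemma 4 gives
$$\mu_t(F^k_t)=\int_{(0,t]}J_k\,d(N-N^c),\qquad t\le4^k.$$
The process $\Xi_s=\int_{(0,s]}\varphi(\Gamma)\,dN^c$ is predictable. Multiplying every $J_k$ by $\mathbf 1_{\{\Xi_s\le L\}}$ changes nothing on $\{\Xi_\infty\le L\}$. By (5.3), these events exhaust the probability space as $L\to\infty$, up to a null set. We may therefore assume that $\int\varphi(\Gamma)\,dN^c\le L$.

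Note that $\min(\Gamma,\Gamma^2)\le2\varphi(\Gamma)$. For the part where $\Gamma\le1$, Doob's inequality and orthogonality give
$$\sum_k\mathbb E\sup_t\Big|\int_{(0,t]}J_k\mathbf 1_{\{\Gamma\le1\}}\,d(N-N^c)\Big|^2\le4\,\mathbb E\int\Gamma^2\mathbf 1_{\{\Gamma\le1\}}\,dN^c\le8L.$$
For the rest, Minkowski's inequality gives
$$\Big(\sum_k\Big(\int|J_k|\mathbf 1_{\{\Gamma>1\}}\,d(N+N^c)\Big)^2\Big)^{1/2}\le\int\Gamma\,\mathbf 1_{\{\Gamma>1\}}\,d(N+N^c).$$
The right side has expectation at most $4L$. Both parts are thus almost surely square summable in $k$. ∎

**Proof of Theorem 3.** Given $t>1$, let $k$ satisfy $\ell(t)=2^k$. Take the path with weight $\mu_t$ on $[0,t]$ and continue it by the reference walk. Let $\mathsf m_t$ be the resulting distribution of $X^{(4^k)}$, a measure on $\mathbb D$ of total mass $W_t$. For $f$ satisfying (5.1),
$$\mathsf m_t(f)=\mu_t(F_t^k)+W_t\,\mathbf Ef(X^{(4^k)}). \tag{5.4}$$
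The first term tends to zero almost surely, by Proposition 8.

Since $\mathbb D$ is separable, it has a countable convergence-determining family of bounded Lipschitz functions. These are also Lipschitz for the supremum norm, which dominates the Skorokhod metric. By (5.4) and Donsker's theorem, almost surely $\mathsf m_t$ converges weakly to $W_\infty\,\mathrm{Law}(B)$.

Next put $\Theta_\lambda\omega=\lambda^{-1/2}\omega(\lambda\,\cdot)$. Then $X^{(t)}=\Theta_{\lambda(t)}X^{(4^k)}$, where $\lambda(t)=t4^{-k}\in[\frac14,1]$. Any sequence $t_n\to\infty$ has a subsequence along which $\lambda(t_n)$ converges to some $\lambda$. Along it, if $\omega_n\to\omega$ with $\omega$ continuous, then $\Theta_{\lambda(t_n)}\omega_n\to\Theta_\lambda\omega$ uniformly. The extended continuous mapping theorem and Brownian scaling now prove the convergence for all bounded continuous $f$.

For unbounded $f$, apply (5.4) to $(1+\|\omega\|)^{q'}$ for a sequence $q'\uparrow p/2$. By (2.3) and $\|X^{(t)}\|\le2\|X^{(4^k)}\|$,
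$$\limsup_{t\to\infty}\mu_t\big((1+\|X^{(t)}\|)^{q'}\big)<\infty\quad\text{almost surely.}$$
This gives the uniform integrability needed for functions of growth order $q<q'$.

Finally, (4.1) gives $\Phi(u)\ge\Phi(1)u^2$ on $[0,1]$. So $\mathbb E[W_tR_t]$ is integrable by Lemma 5. The argument for (4.5) works with $u^2$ in place of $\Phi$, and at any restart time allowed in (2.2). It shows that $\mathbb E[W_tR_t]$ is nonincreasing. ∎

## 6. Proofs of Theorems 1 and 2

### 6.1 The nonconservative case

Let $\eta_0=\delta_0$ and $\mathbb P(|K|\ne1)>0$. The process of Section 1 corresponds to $D_{0,v}=K_v-\delta_{v,0}$, with all other rows zero. This satisfies (N)(i).

The dual process corresponds to $D_{u,0}=K_u-\delta_{u,0}$, with all other columns zero. This satisfies (N)(ii) when $\mathbb E|K|^2<\infty$.

Under regular growth, Theorem 3 gives the almost sure statements of Theorem 1 and the overlap bound. If $W_\infty=0$ almost surely, then (1.2) is trivial for bounded $f$.

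### 6.2 The conservative case

Let $\eta_0=\delta_0$ and $|K|=1$ almost surely. Then $W_t=1$ by Lemma 4, whose proof does not use (N). The model is a random walk in a space-time random environment. The discrete-time counterpart of this case is due to Rassoul-Agha and Seppäläinen [16]. We give a direct proof.

The case $K=\delta_0$ is trivial. Otherwise, since $K$ is not coalescing,
$$\delta_2:=\mathbb E\sum_{y,y'}K_yK_{y'}|y-y'|>0.$$
Let $V(\eta)=\sum_{x,x'}\eta_x\eta_{x'}|x-x'|$. An update at $z$ changes $V$ by
$$2\eta_z\sum_{x\ne z}\eta_x\sum_yK_y\big(|z-x+y|-|z-x|\big)+\eta_z^2\sum_{y,y'}K_yK_{y'}|y-y'|.$$
This is at most $2\eta_z\sum_yK_y|y|$ in absolute value, so the jumps of $V$ are integrable. By (1.1) and (2.1), $\eta_t$ is a pure jump process of locally finite variation in $\ell^1$ with weight $1+|x|$. Since $V$ is a bounded quadratic form on that space, $V(\eta_t)$ is the sum of its jumps.

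Average the first term over $K$, sum over $z$, and symmetrize in $x$ and $z$. The result is
$$\sum_{x\ne z}\eta_x\eta_z\sum_y\mathbb EK_y\,\big(|z-x+y|+|z-x-y|-2|z-x|\big)\ge0.$$
Therefore, for integers $T\ge1$,
$$\delta_2\int_0^T\mathbb ER_t\,dt\le\mathbb EV(\eta_T)\le2\,\mathbf E|\hat X_T|\le C\sqrt T.$$

Now let $f$ be bounded and Lipschitz, and define $F^k$ as in Section 5. Then $|F^k_s(\gamma\oplus y)-F^k_s(\gamma\oplus0)|\le C2^{-k}|y|$. Since $\sum_vD_{0,v}=0$,
$$|J^{F^k}|\le C2^{-k}\eta_{s-,z}\sum_yK_y|y|.$$
Also $\mathbb E(\sum_yK_y|y|)^2\le\sum_y|y|^2\mathbb EK_y<\infty$. By Lemma 4 and Doob's inequality,
$$\mathbb E\sup_{t\le4^k}|\mu_t(F^k_t)|^2\le C4^{-k}\int_0^{4^k}\mathbb ER_t\,dt\le C2^{-k}.$$
So the conclusion of Proposition 8 holds for these $f$. The almost sure invariance principle follows exactly as in the proof of Theorem 3.

### 6.3 General initial conditions and convergence in mean

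By linearity, $\bar\eta_t=\sum_y\eta_{0,y}\bar\eta^y_t$, where $\eta^y$ starts from $\delta_y$. Each summand satisfies (1.2) almost surely, because a fixed translation does not affect the limit. The maximal inequality gives
$$\mathbb P\Big(\sup_t\sum_{|y|>n}\eta_{0,y}W^y_t>\varepsilon\Big)\le\varepsilon^{-1}\sum_{|y|>n}\eta_{0,y}.$$
The supremum decreases in $n$, so it tends to zero almost surely. This proves (1.2) for $\eta_0$, and it shows that $W_\infty=\sum_y\eta_{0,y}W^y_\infty$.

Applying the last identity from time $s$ onward gives $\mathbb E[W_\infty\mid\mathcal F_s]=W_s\,\mathbb EW^0_\infty$. Letting $s\to\infty$ shows that regular growth forces $\mathbb EW^0_\infty=1$. Hence $W$ is uniformly integrable.

The sum in (1.2) is bounded by $W_t\sup|f|$, so it converges in $L^1$. If $W$ is bounded in $L^\alpha$, Doob's inequality and dominated convergence give convergence in $L^\alpha$. This completes the proof of Theorem 1. ∎

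### 6.4 Proof of Theorem 2

The case $\zeta\equiv1$ is classical. Otherwise, add an independent layer $(\zeta_{0,x})$ to the environment. Let $\pi$ be the step distribution, and take
$$D^{n,z}_{0,v}=(\zeta_{n-1,z}-1)\pi(v),$$
with all other rows zero. Then (N)(i) holds and $A_n(x,y)=\zeta_{n-1,x}\pi(y-x)$.

The restriction of $\mu_{n+1}$ to the first $n$ steps is $\zeta_{0,0}Z_n\mathbf P^\zeta_n$. Also $X^{(n)}=\Theta_{n/(n+1)}X^{(n+1)}$. Theorem 3 and the continuous mapping argument above therefore give the conclusions almost surely on $\{\zeta_{0,0}>0,\ \lim_n Z_n>0\}$.

The event $\{\zeta_{0,0}>0\}$ has positive probability and is independent of the original environment. It can thus be dropped. ∎

## 7. Regular growth without square integrability

**Proposition 9.** *For every $d\ge3$, there is a $K$ satisfying all the standing hypotheses of [12, Theorem 1.2.1] for which regular growth holds and $\sup_t\mathbb EW_t^2=\infty$.*

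*Proof.* We use a fractional moment estimate, in the spirit of [6]. Fix $\alpha\in(1+2/d,2)$, let $\varepsilon>0$ be small, and let $M\ge2\varepsilon$. Define $K$ as follows:

* $K=\delta_0+\varepsilon\delta_e$ with probability $1/(4d)$, for each of the $2d$ unit vectors $e$;
* $K=(1+M)\delta_0$ with probability $(\varepsilon/M)^\alpha$;
* $K=\delta_0$ otherwise.

This $K$ is bounded, of finite range and genuinely $d$-dimensional. Since $K-\delta_0$ has at most one nonzero coordinate, the orthogonality condition of [12] holds.

The reference walk is the simple random walk with jump rate $\varepsilon/2$. Its Green function $G$ does not depend on $M$. By [12, Theorem 1.2.1], $W$ is bounded in $L^2$ if and only if
$$G(0)\sum_x\mathbb E(K_x-\delta_{x,0})^2<2.$$
The sum is at least $\varepsilon^\alpha M^{2-\alpha}$, so the condition fails for large $M$.

It remains to prove regular growth for small $\varepsilon$, uniformly in $M$. Start from $\delta_0$. In what follows, $C$ depends only on $d$ and $\alpha$. We have $\mathbb E\Lambda^\alpha\le2\varepsilon^\alpha$. The Burkholder–Davis–Gundy inequality and subadditivity of $x\mapsto x^{\alpha/2}$ give
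$$\mathbb E\Big|\int J\,d(N-N^c)\Big|^\alpha\le C\,\mathbb E\int|J|^\alpha\,dN^c. \tag{7.1}$$

Put $u(t)=\sum_x\mathbb E\bar\eta_{t,x}^\alpha$ and $g(t)=\sum_x\mathbf P(X_t=x)^\alpha$. The function $u$ is locally bounded because $|K|$ is bounded. The standard heat kernel bound gives $g(t)\le C(1+\varepsilon t)^{-d(\alpha-1)/2}$, so $\int_0^\infty g\le C/\varepsilon$.

Apply Lemma 4 and (7.1) to $F=\mathbf 1_{\{X_t=x\}}$, and sum over $x$. This yields
$$u(t)\le Cg(t)+C\varepsilon^\alpha\int_0^tu(s)\,g(t-s)\,ds.$$
Integrating gives $\int_0^Tu\le C/\varepsilon+C\varepsilon^{\alpha-1}\int_0^Tu$. For small $\varepsilon$ it follows that $\int_0^\infty u<\infty$.

Applying Lemma 4 and (7.1) with $F=1$ now gives
$$\sup_t\mathbb E|W_t-1|^\alpha\le C\varepsilon^\alpha\int_0^\infty u<\infty.$$
Hence $W$ is uniformly integrable and $\mathbb EW_\infty=1$. ∎

## References

1. S. Albeverio and X. Y. Zhou, *A martingale approach to directed polymers in a random environment*, J. Theoret. Probab. 9 (1996).
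2. E. Bolthausen, *A note on the diffusion of directed polymers in a random environment*, Comm. Math. Phys. 123 (1989).
3. P. Carmona and Y. Hu, *On the partition function of a directed polymer in a Gaussian random environment*, Probab. Theory Related Fields 124 (2002).
4. F. Comets, T. Shiga and N. Yoshida, *Directed polymers in a random environment: path localization and strong disorder*, Bernoulli 9 (2003).
5. F. Comets and N. Yoshida, *Directed polymers in random environment are diffusive at weak disorder*, Ann. Probab. 34 (2006).
6. M. R. Evans and B. Derrida, *Improved bounds for the transition temperature of directed polymers in a finite-dimensional random medium*, J. Stat. Phys. 69 (1992).
7. J. Imbrie and T. Spencer, *Diffusion of directed polymers in a random environment*, J. Stat. Phys. 52 (1988).
8. S. Junk, *New characterization of the weak disorder phase of directed polymers in bounded random environments*, Comm. Math. Phys. 389 (2022); arXiv:2105.03107.
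9. S. Junk, *Stability of weak disorder phase for directed polymer with applications to limit theorems*, arXiv:2105.04082.
10. S. Junk and H. Lacoin, *Local limit theorem for directed polymers in a random environment in the full weak disorder regime*, arXiv:2611.02998.
11. H. Lacoin, *A short proof of diffusivity for the directed polymers in the weak disorder phase*, arXiv:2410.07068.
12. Y. Nagahata and N. Yoshida, *Central limit theorem for a class of linear systems*, Electron. J. Probab. 14 (2009), 960–977; arXiv:0805.0342.
13. Y. Nagahata and N. Yoshida, *A note on the diffusive scaling limit for a class of linear systems*, Electron. Commun. Probab. 15 (2010), 68–78.
14. Y. Nagahata and N. Yoshida, *Localization for a class of linear systems*, Electron. J. Probab. 15 (2010).
15. M. Nakashima, *Central limit theorem for linear stochastic evolutions*, J. Math. Kyoto Univ. 49 (2009), 201–224.
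16. F. Rassoul-Agha and T. Seppäläinen, *An almost sure invariance principle for random walks in a space-time random environment*, Probab. Theory Related Fields 133 (2005).
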